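\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}
\newtheorem{Ex}[Cor]{Example}

\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}} \def\P{{\mathbb P}}
\def\e{\varepsilon} \def\fp{{\mathfrak p}} \def\cL{{\mathcal L}}
\def\vol{\operatorname{vol}} \def\Re{\operatorname{Re}}

\begin{document}

\title{Zero counting for arbitrary polynomial differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $K$ be a compact piece of a trajectory of a polynomial vector
  field in $\C^n$, and let $\kappa$ be the dimension of its Zariski
  closure. We prove that $K$ has $O(d^{2\kappa-1})$ isolated
  intersections with any algebraic hypersurface of degree $d$. Nothing
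  is assumed about the field of definition or the invariant varieties
  of the vector field, and the bound does not involve the coefficients
  of the hypersurface. For real trajectories we obtain the optimal
  order $O(d^\kappa)$.

  The real estimate extends to systems of Noetherian equations in any
  number of variables and has a version uniform in the differential
  equations. This gives a polynomial bound in Khovanskii's conjecture.
  As an application we bound the number of rational points on
  transcendental planar images of $K$ by a power of the logarithm of
  the height.
\end{abstract}
\maketitle

\section{Introduction}

Let $\xi$ be a polynomial vector field in $\C^n$, regarded also as a
derivation of $\C[x_1,\ldots,x_n]$, and let $\bar D\subset\C$ be the
closed unit disc. A map called holomorphic or analytic on a closed set
is understood to be so on a neighborhood of it. Degree bounds such as
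$d$ and $\delta$ are always at least $1$. For an analytic map $\phi$
with connected domain and values in $\C^n$ or $\R^n$, we write
$\kappa(\phi)$ for the dimension of the Zariski closure of its image.
We use the following notion from \cite{B19}, which allows a trajectory
to pass through zeros of $\xi$.

\begin{Def}
  A holomorphic map $\phi:\bar D\to\C^n$ is a \emph{parametrized
  trajectory} of $\xi$ if $\xi\circ\phi\not\equiv0$ and
  $\phi'\wedge(\xi\circ\phi)\equiv0$.
\end{Def}

Binyamini \cite[Theorem~1]{B19} proved that if $\deg P=d$ and
$P\circ\phi\not\equiv0$, then $P\circ\phi$ has
$O(d^{2\kappa(\dim V+1)}\log d)$ zeros in $\bar D$. Here
$\kappa=\kappa(\phi)$, and $V$ is an invariant variety containing the
trajectory, so that $\dim V\ge\kappa$. His theorem has two hypotheses:
$\xi$ and $V$ are defined over $\bar\Q$, and $\xi$ has
\emph{constructible orbits} in $V$, which means that the Zariski
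closures of the orbits in $V$ have bounded degree. Our main result
removes both hypotheses and lowers the exponent from quadratic to
linear in $\kappa$.

\begin{Thm}\label{thm:main}
  Let $\phi$ be a parametrized trajectory of any polynomial vector
  field in $\C^n$, and put $\kappa=\kappa(\phi)$. There is a constant
  $C_\phi$ such that for all $P\in\C[x_1,\ldots,x_n]$ of degree at
  most $d$ with $P\circ\phi\not\equiv0$,
  \begin{equation}
    \#\{z\in\bar D:P(\phi(z))=0\}\le C_\phi\, d^{2\kappa-1},
  \end{equation}
  where the zeros are counted with multiplicities.
\end{Thm}

We deduce Theorem~\ref{thm:main} from a real statement, in which time
may have any dimension.

\begin{Def}
  Let $\xi_1,\ldots,\xi_r$ be real polynomial vector fields in $\R^n$,
  not necessarily commuting. An analytic map $\phi$ from a connected
  open set or a cube in $\R^r$ to $\R^n$ is a \emph{Noetherian chain}
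  for these fields if
  \begin{equation}\label{eq:chain}
    \partial\phi/\partial t_a=\xi_a\circ\phi,\qquad a=1,\ldots,r.
  \end{equation}
\end{Def}

For $r=1$ this is just a solution of $\dot x=\xi_1(x)$. We write $b_0$
for the number of connected components. It bounds in particular the
number of isolated points.

\begin{Thm}\label{thm:real}
  Let $\phi:[0,R]^r\to\R^n$ be a Noetherian chain and put
  $\kappa=\kappa(\phi)$. There is a constant $C_\phi$ such that
  \begin{equation}
    b_0(\phi^{-1}(Z))\le C_\phi\, d^{\kappa}
  \end{equation}
  whenever $Z\subset\R^n$ is the common zero set of real polynomials
  of degree at most $d$.
\end{Thm}

For $r=1$ the exponent $\kappa$ is optimal for \emph{every}
non-constant $\phi$; see \S\ref{sec:remarks}. The dependence on the
chain can also be controlled.

\begin{Thm}\label{thm:uniform}
  Let $\phi$ and $Z$ be as in Theorem~\ref{thm:real}. Suppose that
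  $\deg\xi_a\le\delta$, and that $|\xi_a|\le L$ at all points of
  $\C^n$ within distance $1$ of $\phi([0,R]^r)$. Then
  \begin{equation}
    b_0(\phi^{-1}(Z))\le C\,(1+LR)^r\,\delta^{c}\,d^n .
  \end{equation}
  If the fields $\xi_a$ commute, and in particular if $r=1$, then
  \begin{equation}
    b_0(\phi^{-1}(Z))\le C\,(1+LR)^r\,(d+\delta)^n .
  \end{equation}
  The constants $C,c$ depend only on $n$ and $r$.
\end{Thm}

By taking real and imaginary parts, Theorems~\ref{thm:real}
and~\ref{thm:uniform} apply also to holomorphic chains, with
$n,r,\kappa$ at most doubled.

The closest earlier work is the following. Multiplicities at a single
point of a trajectory were bounded polynomially by Nesterenko
\cite{Nes} and Gabrielov \cite{Gab}. Khovanskii \cite{Kho} proved
global polynomial bounds for real Pfaffian functions, where the
differential equations are triangular. For general vector fields
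Novikov and Yakovenko \cite{NY99} gave an explicit global bound, which
is an iterated exponential in $d$. Polynomial bounds under arithmetic
assumptions appear in \cite{B19} and in the work of Comte and Yomdin
\cite{CY}. Recently Binyamini and Salant \cite{BS} treated Zariski
dense trajectories of fields over $\bar\Q$ that satisfy a form of
Nesterenko's D-property. For $P$ with coefficients in a fixed number
field they bound the number of complex zeros by $O((d+h(P))^n)$, where
$h(P)$ is the logarithmic height. Theorem~\ref{thm:main} needs none of
these assumptions and has no height term, though its exponent is
larger. For real zeros on a real solution, Theorem~\ref{thm:real}
reaches the exponent of \cite{BS} with no assumptions and no height
term. A recent account of the problem is given in \cite{BHKS}.

For $r>1$, Khovanskii conjectured that the number of isolated
solutions of Noetherian equations in a bounded domain has an explicit
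bound; see \cite{GK} for a local form. Binyamini \cite{B24} proved
this with a primitive recursive bound. The polynomial bounds of
\cite{B22} hold over number fields, and they depend on heights and on
the distance to the locus where leaves meet the variety improperly. As
far as we know, no unconditional bound polynomial in $d$ was available
before, even for $r=1$.

\subsection{Application: rational points on trajectories}

For $X\subset\C^2$ let $N(X,H)$ be the number of points of $X\cap\Q^2$
whose coordinates have numerators and denominators of absolute value
at most $H$. We need a result of Masser, in the simplified form stated
in \cite{B19}.

\begin{Prop}[{\cite[Proposition~2]{Mas}}]\label{prop:masser}
  Let $\Phi$ be a holomorphic map from a closed disc to $\C^2$, and
  let $X$ be the image of the concentric closed disc of half the
  radius. For $H\ge3$, the points counted by $N(X,H)$ lie on one
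  algebraic curve of degree $O_\Phi(\log H)$.
\end{Prop}

\begin{Cor}\label{cor:rational}
  Let $\phi$ be a parametrized trajectory of any polynomial vector
  field, $\kappa=\kappa(\phi)$, and let
  $\Phi=(P_1\circ\phi,P_2\circ\phi)$ for two polynomials $P_1,P_2$. If
  the image $X$ of $\Phi$ lies on no algebraic curve, then
  \begin{equation}
    N(X,H)=O\big((\log H)^{2\kappa-1}\big).
  \end{equation}
  If instead $\phi:[0,R]\to\R^n$ solves a real polynomial differential
  equation and $P_1,P_2$ are real, the same holds with exponent
  $\kappa$.
\end{Cor}
\begin{proof}
  Cover the domain of $\phi$ by finitely many discs such that $\Phi$
  is holomorphic on the doubled discs. By
  Proposition~\ref{prop:masser}, the points to be counted lie on
  boundedly many curves $\{Q=0\}$ with $\deg Q=O(\log H)$. Since these
  points are real, we may take $Q$ real. By assumption
  $Q(P_1,P_2)\circ\phi\not\equiv0$. Apply Theorem~\ref{thm:main},
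  respectively Theorem~\ref{thm:real}, to $Q(P_1,P_2)$.
\end{proof}

The deduction is the one used in \cite{B19}. There it gives
$O((\log H)^{2\kappa(\dim V+1)}\log\log H)$ under the two hypotheses
recalled above.

\subsection{Outline of the proof}

The proofs in \cite{B19,BS} bound $\max|P\circ\phi|$ from below and
then use Jensen's formula. No such lower bound holds in general
(Example~\ref{ex:liouville}), and we proceed differently.

Suppose that $r=1$. In a flow box the trajectory is given by equations
$h_1=c_1,\ldots,h_m=c_m$, where the $h_j$ are first integrals.
Khovanskii's Rolle argument \cite{Kho} replaces these equations, one
at a time, by Jacobian equations without decreasing the number of
solutions. After $m$ steps the values of the $h_j$ have disappeared,
and with them all reference to our particular trajectory. What remains
is a system of degree $O(d)$ in $x$ that involves the
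\emph{derivatives} of the $h_j$.

These derivatives are transcendental functions, but we have great
freedom in choosing the $h_j$. We take them to be random polynomials
in a fixed system of first integrals. Their derivatives transversal to
the flow then behave like free variables $w$, and the differential
equation expresses all the other derivatives algebraically through $x$
and $w$. So the final system defines an \emph{algebraic} set in the
space of $(x,w)$. The average number of solutions is at most a
constant times the volume of a bounded piece of this set, and
B\'ezout's theorem bounds that volume. The transcendental flow enters
only through a Lipschitz constant, which does not depend on $P$.

The individual tools are known. Rolle's theorem is combined with
integral geometry in \cite{NY96} to bound the oscillation of space
curves, and the volume estimate for algebraic sets is classical, see
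\cite{YC}. The step we believe to be new is the averaging over first
integrals.

\section{Preliminaries}

Until \S\ref{sec:complex}, constants implicit in $O(\cdot)$ depend only
on $n$ and $r$. Norms are Euclidean. A solution of a square system of
equations is \emph{nondegenerate} if the Jacobian does not vanish
there.

\subsection{A B\'ezout estimate}

\begin{Lem}\label{lem:bezout}
  Let $V\subset\C^N$ be an irreducible variety of dimension $m$.
  Consider any family of polynomials on $\C^N\times\C^p$ of degree at
  most $A\ge1$ in the first group of variables and at most $B\ge1$ in
  the second. It has at most $\binom{m+p}{m}A^mB^p\deg V$ isolated
  common zeros on $V\times\C^p$.
\end{Lem}
\begin{proof}
  Embed $\bar V\times\P^p$ by the forms of bidegree $(A,B)$. The image
  has the stated number as its degree, and the equations become
  linear. A linear section of a projective variety has no more
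  irreducible components than the degree of the variety
  \cite[Example~12.3.1]{Ful}.
\end{proof}

\subsection{The Khovanskii--Rolle lemma}

Let $h:Y\to\R^k$ be a smooth map on a $k$-dimensional manifold. Denote
by $\mu(h)$ the supremum, over $c\in\R^k$, of the number of
nondegenerate solutions of $h=c$. For $k=0$ this is $\#Y$. The next
lemma is Khovanskii's \cite{Kho}. We include a proof of the form we
need.

\begin{Lem}\label{lem:rolle}
  Let $Y$ be a compact manifold without boundary of dimension $k\ge1$,
  with a volume form $\omega$. Let $h=(h',h_k):Y\to\R^{k-1}\times\R$
  be smooth and define $J$ by $dh_1\wedge\cdots\wedge dh_k=J\omega$.
  If $\mu(h)\ge T$ for an integer $T\ge1$, then there is $\e_0>0$ such
  that
  \[
    \mu\big(h'|_{\{J=\e\}}\big)\ge T
  \]
  for every regular value $\e\in(0,\e_0)$ of $J$.
\end{Lem}
\begin{proof}
  Nondegenerate solutions persist under perturbation. By Sard's
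  theorem we can therefore find a regular value $(c',c_k)$ of $h$,
  with at least $T$ preimages, such that $c'$ is a regular value of
  $h'$. By compactness there are $\e_0>0$ and a neighborhood $U$ of
  $c'$ with the following properties: each $c''\in U$ is a regular
  value of $h'$, the fiber $h^{-1}(c'',c_k)$ has at least $T$ points,
  and $|J|>\e_0$ on this fiber.

  Given $\e$, choose $c''\in U$ that is a regular value of
  $h'|_{\{J=\e\}}$. The curve $\Gamma=\{h'=c''\}$ is a finite union of
  circles. The identity
  $dh_1\wedge\cdots\wedge dh_{k-1}\wedge\alpha=\alpha(v)\omega$, for
  all $1$-forms $\alpha$, defines a nowhere vanishing tangent field
  $v$ on $\Gamma$, and $vh_k=J$. Thus the zeros of $h_k-c_k$ on
  $\Gamma$ are simple, and $J$ has opposite signs at consecutive
  zeros. On a circle there are as many arcs between consecutive zeros
  as there are zeros. Each such open arc contains a point where
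  $J=\e$. This gives $T$ solutions of $h'=c''$ on $\{J=\e\}$, and they
  are nondegenerate by the choice of $c''$.
\end{proof}

\subsection{Admissible equations}\label{sec:admissible}

Let $\phi$ be a Noetherian chain with $\deg\xi_a\le\delta$. Let
$\fp\subset\R[x_1,\ldots,x_n]$ be the prime ideal of polynomials
vanishing on its image. By \eqref{eq:chain} we have
$\xi_a\fp\subset\fp$. Since mixed partial derivatives of $\phi$ agree,
$\fp$ also contains the coefficients of every bracket $[\xi_a,\xi_b]$.

Call a tuple $G=(G_1,\ldots,G_k)$ of elements of $\fp$ \emph{regular}
if some $k\times k$ minor $\Delta$ of its Jacobian matrix is not in
$\fp$. The empty tuple is regular, with $\Delta=1$. Put $m=n-k$, and
number the variables so that $\Delta$ is the minor for
$x_{m+1},\ldots,x_n$. Let $g\ge1$ be a bound for the degrees of the
$G_j$.

The set $\{G=0,\ \Delta\ne0\}\subset\C^n$ is smooth of dimension $m$
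and meets the image of $\phi$. By analytic continuation, exactly one
irreducible component $X$ of $\{G=0\}$ contains this image. We have
$\dim X=m$ and $\deg X\le g^n$. The set
\[
  M=X\cap\R^n\cap\{\Delta\ne0\}
\]
is a real analytic manifold, on which $y_i=x_i|_M$, $1\le i\le m$, are
local coordinates. By Cramer's rule there are real polynomial vector
fields $\eta_1,\ldots,\eta_m$ of degree at most $ng$ such that
\begin{equation}\label{eq:eta}
  \eta_iG_j=0,\qquad
  \partial/\partial y_i=u\,\eta_i\ \text{ on }M,\qquad
  \text{where }u:=1/\Delta .
\end{equation}

\begin{Def}
  A regular tuple $G$ is \emph{admissible} if the polynomials
  $\xi_aG_j$ and the coefficients of the brackets $[\xi_a,\xi_b]$ all
  vanish on $X$.
\end{Def}

In this case the $\xi_a$ restrict to commuting vector fields on $M$.

\begin{Lem}\label{lem:admissible}
  \leavevmode
  \begin{enumerate}
  \item There is an admissible tuple with $m=\kappa(\phi)$.
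  \item If the $\xi_a$ commute, the empty tuple is admissible.
  \item There is an admissible tuple with $g=O(\delta^{c})$, where $c$
    depends only on $n$.
  \end{enumerate}
\end{Lem}
\begin{proof}
  For (1), choose $n-\kappa(\phi)$ elements of $\fp$ whose
  differentials are independent at a generic point of the Zariski
  closure of the image. Then $X$ equals this closure, so all of $\fp$
  vanishes on $X$. Part (2) is clear.

  For (3) we differentiate until an equation becomes regular, as in
  the stratification procedure of \cite{GV}. Begin with the empty
  tuple. Suppose that $G$ is regular but not admissible, and take
  $g\ge\delta$. Then some $S\in\fp$ of degree at most $2g$ does not
  vanish identically on $X$. Pick a point $p$ of the image of $\phi$
  with $\Delta(p)\ne0$. Cutting $X$ by $m-1$ generic hyperplanes
  through $p$ and using B\'ezout's theorem, we see that $S|_X$
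  vanishes at $p$ to order at most $2g^{n+1}$. By \eqref{eq:eta}, some
  $\eta_{i_1}\cdots\eta_{i_l}S$ with $l\le2g^{n+1}$ is nonzero at $p$,
  and so lies outside $\fp$.

  Choose a shortest word with $\eta_{i_1}\cdots\eta_{i_l}S\notin\fp$.
  Then $l\ge1$, and $G_{k+1}:=\eta_{i_2}\cdots\eta_{i_l}S$ lies in
  $\fp$. At a point of the image where
  $\Delta\cdot\eta_{i_1}G_{k+1}\ne0$, the differentials of
  $G_1,\ldots,G_{k+1}$ are independent, because $\eta_{i_1}G_j=0$ for
  $j\le k$. So $(G,G_{k+1})$ is regular, and
  $\deg G_{k+1}\le2g+2ng^{n+2}$. A regular tuple has at most $n$
  entries, so the process stops after at most $n$ steps.
\end{proof}

\section{Random first integrals}

This section proves the following local estimate, on which the three
theorems rest. Put $\rho=\rho(r)=1/(16r)$.

\begin{Prop}\label{prop:local}
  Suppose that $\deg\xi_a\le\delta$ and that $|\xi_a|\le1$ on the unit
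  ball of $\C^n$. Let $\phi$ be a Noetherian chain on a connected open
  set, with graph contained in $\{|t|^2+|x|^2<\rho^2\}$. Let $G$ be
  admissible for $\phi$, with $m,g$ as in \S\ref{sec:admissible}. Let
  $Q_1,\ldots,Q_r\in\R[t,x]$ have degree at most $d$ in $x$ and at
  most $3$ in $t$. Then the system
  \begin{equation}\label{eq:system}
    Q_1(t,\phi(t))=\cdots=Q_r(t,\phi(t))=0
  \end{equation}
  has $O\big(g^{n+1}(d+\delta+g)^m\big)$ nondegenerate solutions.
\end{Prop}

If $m=0$ then $\phi$ is constant and B\'ezout's theorem applies, so we
assume $m\ge1$. We fix $T\ge1$ nondegenerate solutions of
\eqref{eq:system} and bound $T$.

\subsection{First integrals and their jets}

For complex $t,x$ with $|t|,|x|<4\rho$, define
\[
  F(t,x)=\exp(-t_1\xi_1)\circ\cdots\circ\exp(-t_r\xi_r)(x).
\]
Here $\sum|t_a|<1/4$ and $|x|<1/4$, so $F$ is holomorphic and
$|F|<1/2$. The composition of the inverse flows in the opposite order
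maps the ball of radius $3/4$ into the unit ball and inverts
$F(t,\cdot)$. By the Cauchy estimates, on $\{|t|,|x|\le2\rho\}$ the
derivatives of $F$ of order at most $n+1$ are $O(1)$, and so is
$(\det\partial F/\partial x)^{-1}$. From now on $t$ and $x$ are real.

Since the $\xi_a$ commute on $M$, we have
\begin{equation}\label{eq:integral}
  (\partial/\partial t_a+\xi_a)F(t,x)=0\qquad\text{for }x\in M.
\end{equation}
Indeed, for fixed $x\in M$ this holds for small $t$, and hence for all
$|t|<4\rho$ by analyticity. The set of $t$ with $\phi(t)\in M$ is
dense in the domain of $\phi$, so $F(t,\phi(t))$ is constant.

Introduce parameters $\lambda=(\lambda_{j\alpha})\in\R^q$, where
$1\le j\le m$ and $\alpha\in\Z_{\ge0}^n$ satisfies $1\le|\alpha|\le n$.
Thus $q=O(1)$. Set
\begin{equation}
  h_j(t,x)=\sum_\alpha\lambda_{j\alpha}F(t,x)^\alpha,\qquad
  w_{j\alpha}=\partial_x^\alpha h_j(t,x).
\end{equation}
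The derivatives $\partial_x^\alpha$ are taken in the ambient space
$\R^n$. We have $w=W(t,x)\lambda$ for a $q\times q$ matrix $W$.

\begin{Lem}\label{lem:W}
  On $\{|t|,|x|\le2\rho\}$ the matrix $W$ is invertible. The entries
  of $W$ and $W^{-1}$ and their first derivatives are $O(1)$.
\end{Lem}
\begin{proof}
  For each $j$, the map $\lambda\mapsto w$ first takes a polynomial of
  degree at most $n$ to its $n$-jet at the point $F(t,x)$, both modulo
  constants. This is a unipotent map. It then pulls the jet back by
  $F(t,\cdot)$. This second map is block triangular, and its diagonal
  blocks are symmetric powers of $\partial F/\partial x$. So, up to a
  nonzero factor depending only on $n$ and $m$, $\det W$ is a power of
  $\det\partial F/\partial x$. The entries of $W$ are universal
  polynomials in $F$ and its derivatives of order at most $n$. The
  bounds now follow from those for $F$.
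\end{proof}

We add one more variable $s$ and work on the manifold
\[
  \Omega=\{(t,s,x)\in\R^r\times\R\times M:\ |t|,|x|<2\rho\}.
\]
It has dimension $\nu=r+1+m$ and local coordinates $z=(t,s,y)$. By
\eqref{eq:eta}, the $z$-derivatives of the functions $x_i$ and $u$ on
$\Omega$ are polynomials in $(x,u)$ of degree $O(g)$.

\begin{Lem}\label{lem:jets}
  For $1\le|\beta|\le n$ we have on $\Omega$
  \[
    \partial_z^\beta h_j=\sum_{1\le|\alpha|\le n}
    a_{\beta\alpha}(x,u)\,w_{j\alpha},
  \]
  where the $a_{\beta\alpha}$ are polynomials of degree $O(\delta+g)$
  that do not depend on $\lambda$.
\end{Lem}
\begin{proof}
  The function $h_j$ does not depend on $s$. By \eqref{eq:integral},
  $\partial h_j/\partial t_a=-\xi_ah_j$ on $\Omega$. The fields
  $\xi_a$ and $\partial/\partial y_i=u\eta_i$ are tangent to $M$ and
  commute with the $\partial/\partial t_b$. Hence
  $\partial_z^\beta h_j$ is either zero or is obtained from $h_j$ by
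  applying $|\beta|$ fields from the list $-\xi_a$, $u\eta_i$. Such a
  composition is a differential operator in $x$ of order at most $n$
  with no term of order zero. Its coefficients are polynomials in
  $(x,u)$ of degree $O(\delta+g)$.
\end{proof}

\subsection{Passing to a compact manifold}

For constants $c_1,\ldots,c_{r+1}$ and $\gamma>0$ put
\begin{equation}\label{eq:E0}
  E_a=Q_a-c_a\quad(1\le a\le r),\qquad
  E_{r+1}=s^2+|t|^2+|x|^2+\gamma u^2-c_{r+1}.
\end{equation}
Let $\cL=\{(t,s,x)\in\Omega:x=\phi(t)\}$. This is a manifold of
dimension $r+1$, and $h=(h_1,\ldots,h_m)$ is constant on it.

The set $\{\Delta\circ\phi=0\}$ has measure zero, and so does its image
under $t\mapsto Q(t,\phi(t))$. So for small generic $c_1,\ldots,c_r$
our $T$ solutions persist and satisfy $\Delta(\phi(t))\ne0$. Choose
$\gamma$ so small that $|t|^2+|x|^2+\gamma u^2<\rho^2$ at these $T$
points, and put $c_{r+1}=\rho^2$. Solving for $s>0$ gives $T$
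nondegenerate solutions of $E_1=\cdots=E_{r+1}=0$ on $\cL$. Finally,
use Sard's theorem to move $c_1,\ldots,c_{r+1}$ slightly, so that these
solutions persist and $0$ is a regular value of $(E_1,\ldots,E_{r+1})$
on $\Omega$.

Then $Y_0=\{E_1=\cdots=E_{r+1}=0\}\subset\Omega$ is a manifold of
dimension $m$. It is compact, since the last equation keeps $|t|,|x|$
away from $2\rho$, bounds $s$, and keeps $\Delta$ away from zero.

\begin{Lem}\label{lem:start}
  For almost every $\lambda$ we have $\mu(h|_{Y_0})\ge T$.
\end{Lem}
\begin{proof}
  The map $h$ takes the same value at the $T$ points of $Y_0\cap\cL$
  just found. At each of them, the tangent spaces of $Y_0$ and of the
  factor $M$ are both complementary to that of $\cL$, on which $dh$
  vanishes. So the point is nondegenerate for $h|_{Y_0}$ exactly when
  $\det(\partial h/\partial y)\ne0$ there. This determinant is a
  polynomial in $\lambda$. It is not identically zero, because by
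  Lemma~\ref{lem:W} the gradients $\partial h_j/\partial x$ at a point
  can be prescribed arbitrarily.
\end{proof}

\subsection{Eliminating the first integrals}

Let $\Lambda=(-1,1)^q$. For $i=0,\ldots,m-1$ define recursively the
following functions on $\Omega\times\R^q$:
\begin{equation}\label{eq:J}
  J_{i+1}=\det\frac{\partial(E_1,\ldots,E_{r+1+i},h_1,\ldots,h_{m-i})}
  {\partial z},\qquad
  E_{r+2+i}=J_{i+1}-\e_{i+1}.
\end{equation}
The numbers $\e_i>0$ will be chosen \emph{independently of $\lambda$}.
For $0\le i\le m$ let $Y_i(\lambda)\subset Y_0$ be the common zero set
of $E_1,\ldots,E_{r+1+i}$ for the given $\lambda$. Let $\Lambda_i$ be
the set of $\lambda\in\Lambda$ for which $0$ is a regular value of
these functions on $\Omega$ and
\[
  \mu\big((h_1,\ldots,h_{m-i})|_{Y_i(\lambda)}\big)\ge T.
\]
This pair of conditions is open in $(\lambda,\e_1,\ldots,\e_i)$, by the
compactness of $Y_0$ and the implicit function theorem.

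\begin{Lem}\label{lem:eliminate}
  The $\e_i$ can be chosen so that $\vol\Lambda_m\ge2^{-m}\vol\Lambda$.
\end{Lem}
\begin{proof}
  Lemma~\ref{lem:start} gives $\vol\Lambda_0=\vol\Lambda$. Suppose
  that $\e_1,\ldots,\e_i$ have been chosen, and write
  $\Lambda_{i+1}(\e)$ for the set obtained with $\e_{i+1}=\e$. Fix
  $\lambda\in\Lambda_i$. Give $Y_i(\lambda)$ the volume form $\omega$
  defined by
  \[
    dE_1\wedge\cdots\wedge dE_{r+1+i}\wedge\omega
    =dz_1\wedge\cdots\wedge dz_\nu .
  \]
  Then $dh_1\wedge\cdots\wedge dh_{m-i}=J_{i+1}\omega$ on
  $Y_i(\lambda)$. By Lemma~\ref{lem:rolle} and Sard's theorem,
  $\lambda\in\Lambda_{i+1}(\e)$ for almost every $\e$ in some interval
  $(0,\e_0(\lambda))$. Fubini's theorem and Fatou's lemma now give
  \[
    \liminf_{\tau\to0^+}\frac1\tau\int_0^\tau
    \vol\Lambda_{i+1}(\e)\,d\e\ \ge\ \vol\Lambda_i .
  \]
  So some $\e$ has $\vol\Lambda_{i+1}(\e)\ge\frac12\vol\Lambda_i$.
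\end{proof}

We now have $\nu$ equations $E=(E_1,\ldots,E_\nu)=0$ on the
$\nu$-dimensional manifold $\Omega$. For every $\lambda\in\Lambda_m$
they have at least $T$ solutions, all nondegenerate.

\begin{Lem}\label{lem:algebraic}
  There are polynomials $\tilde E_1,\ldots,\tilde E_\nu$ in
  $(x,u;t,s,w)$, independent of $\lambda$, such that
  $E_l=\tilde E_l$ on $\Omega\times\R^q$ after the substitution
  $w=W(t,x)\lambda$. They have degree $O(d+\delta+g)$ in $(x,u)$ and
  degree $O(1)$ in $(t,s,w)$.
\end{Lem}
\begin{proof}
  For $l\le r+1$ this is clear from \eqref{eq:E0}. By induction on $i$
  in \eqref{eq:J}, the function $E_{r+1+i}$ is a polynomial in
  $x,u,t,s$ and the derivatives $\partial_z^\beta h_j$ with
  $1\le|\beta|\le i$. Each step differentiates once and takes a
  determinant of size $\nu=O(1)$, and there are $m\le n$ steps. So the
  degree is $O(d+g)$ in $(x,u)$ and $O(1)$ in the other arguments. The
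  undifferentiated functions $h_j$ never occur. Now substitute the
  formulas of Lemma~\ref{lem:jets}.
\end{proof}

\subsection{Averaging}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
  Let $\Sigma\subset\Omega\times\Lambda_m$ be the set $\{E=0\}$. It is
  a manifold of dimension $q$. Its projection to $\Lambda_m$ is a
  local diffeomorphism whose fibers have at least $T$ points. By
  Lemma~\ref{lem:eliminate},
  \begin{equation}\label{eq:lower}
    2^{-m}\vol(\Lambda)\,T\le
    \int_\Sigma|d\lambda_1\wedge\cdots\wedge d\lambda_q|.
  \end{equation}
  Consider the $r+n+q$ functions $\zeta=(t,x,w)$ on $\Sigma$. By
  Lemma~\ref{lem:W} they are $O(1)$. By the same lemma and the
  identity $\lambda=W(t,x)^{-1}w$, each $d\lambda_l$ is a linear
  combination of their differentials with coefficients $O(1)$. Hence
  \begin{equation}\label{eq:compare}
    \int_\Sigma|d\lambda_1\wedge\cdots\wedge d\lambda_q|
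    \le O(1)\sum_I\int_\Sigma|d\zeta_I| .
  \end{equation}
  Here $\zeta_I$ runs over the $q$-tuples of components of $\zeta$,
  and $d\zeta_I$ is the wedge product of their differentials. By the
  area formula,
  \begin{equation}\label{eq:area}
    \int_\Sigma|d\zeta_I|\le
    \vol(\zeta_I(\Sigma))\cdot\mu(\zeta_I|_\Sigma)
    =O\big(\mu(\zeta_I|_\Sigma)\big).
  \end{equation}

  It remains to bound $\mu(\zeta_I|_\Sigma)$. The substitution
  $w=W(t,x)\lambda$ is a diffeomorphism of $\Omega\times\R^q$, and
  $dE$ has rank $\nu$ along $\Sigma$. So the nondegenerate solutions
  of $\zeta_I=c$ on $\Sigma$ give distinct nondegenerate solutions, in
  the local coordinates $(z,w)$, of the polynomial system
  \begin{equation}\label{eq:final}
    \tilde E_1=\cdots=\tilde E_\nu=0,\qquad \zeta_I=c .
  \end{equation}
  Let $\hat X=\{(x,u)\in X\times\C:u\Delta(x)=1\}$. This is a smooth
  irreducible variety of dimension $m$ and degree $O(g^{n+1})$, and
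  $(z,w)$ are also local holomorphic coordinates on
  $\hat X\times\C^{r+1+q}$. Our solutions are therefore isolated
  complex solutions of \eqref{eq:final} on this product.
  Lemmas~\ref{lem:bezout} and~\ref{lem:algebraic} give
  \[
    \mu(\zeta_I|_\Sigma)=O\big(g^{n+1}(d+\delta+g)^m\big).
  \]
  Together with \eqref{eq:lower}--\eqref{eq:area}, this bounds $T$ as
  required.
\end{proof}

\section{Proof of the main theorems}

\subsection{Connected components}

We pass from nondegenerate solutions to connected components by the
usual critical point method, cf.~\cite{Mil}.

\begin{Prop}\label{prop:global}
  Let $\phi,Z,\delta,L$ be as in Theorem~\ref{thm:uniform}, and let
  $G$ be admissible for $\phi$, with $m,g$ as in
  \S\ref{sec:admissible}. Then
  \[
    b_0(\phi^{-1}(Z))=O\big((1+LR)^r\,g^{n+1}(d+\delta+g)^m\big).
  \]
\end{Prop}
\begin{proof}
  We may assume $L>0$. Rescaling time, we reduce to $L=1$, with $LR$
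  in place of $R$. Divide the cube into $O((1+LR)^r)$ equal closed
  cubes of half-side $\sigma\le\rho(2r)/(2r)$. Since $b_0$ is
  subadditive under unions, it is enough to treat one of them. After
  translations in $t$ and $x$, this cube is $I=[-\sigma,\sigma]^r$ and
  $\phi(0)=0$. Then $|\xi_a|\le1$ on the complex unit ball, and
  $|\phi|\le r\sigma$ on $I$. None of these operations affects
  admissibility.

  Introduce $r$ further time variables $\tau_1,\ldots,\tau_r$, with
  zero vector fields. We regard $\phi$ as a Noetherian chain in
  $(t,\tau)$ on a connected open neighborhood $U$ of $I\times I$. On
  $I\times I$ we have
  \[
    |t|^2+|\tau|^2+|\phi(t)|^2\le3r^2\sigma^2<\rho(2r)^2 ,
  \]
  so for small $U$ Proposition~\ref{prop:local} applies, with $2r$ in
  place of $r$.

  Let $P_1,\ldots,P_l$ define $Z$, and put
  \[
    \Psi(t,\tau,x)=\sum_{i=1}^lP_i(x)^2
    +\sum_{a=1}^r(t_a^2+\tau_a^2-\sigma^2)^2,\qquad
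    \psi(t,\tau)=\Psi(t,\tau,\phi(t)).
  \]
  The zero set of $\psi$ in $U$ is compact and projects onto
  $I\cap\phi^{-1}(Z)$. Suppose that the latter set has at least $T$
  components. Then $\{\psi=0\}$ is a union of $T$ disjoint non-empty
  compact sets. Choose disjoint compact neighborhoods of them in $U$.
  On the boundaries of these neighborhoods $\psi$ has a positive lower
  bound. Hence, for every small enough $\ell\in\R^{2r}$, the function
  $\psi-\langle\ell,(t,\tau)\rangle$ has an interior minimum in each
  of them.

  Take $\ell$ to be a regular value of $\nabla\psi$. Then the system
  $\nabla\psi=\ell$ has at least $T$ nondegenerate solutions. By
  \eqref{eq:chain}, the components of $\nabla\psi$ are the
  restrictions to the graph of $\phi$ of the polynomials
  $(\partial/\partial t_a+\xi_a)\Psi$ and
  $\partial\Psi/\partial\tau_a$. These have degree at most $2d+\delta$
  in $x$ and at most $3$ in $(t,\tau)$. Now
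  Proposition~\ref{prop:local} bounds $T$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:real} and~\ref{thm:uniform}]
  Apply Proposition~\ref{prop:global} to the tuples of
  Lemma~\ref{lem:admissible}. Part (1) has $m=\kappa$, with
  $g,\delta,L$ independent of $d$, and gives Theorem~\ref{thm:real}.
  Part (3) gives the first bound of Theorem~\ref{thm:uniform}. Part
  (2), where $m=n$ and $g=1$, gives the second.
\end{proof}

\subsection{Complex trajectories}\label{sec:complex}

We count complex zeros by the argument principle. The contour is
chosen inside a real algebraic hypersurface, which lowers the exponent
from $2\kappa$ to $2\kappa-1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  If $\phi$ is constant there is nothing to prove. Otherwise we may
  assume that its first coordinate $\phi_1$ is not constant. We have
  \begin{equation}\label{eq:parallel}
    \phi_1'\cdot(\xi\circ\phi)=((\xi x_1)\circ\phi)\cdot\phi' .
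  \end{equation}
  Since $\xi\circ\phi\not\equiv0$, it follows that
  $(\xi x_1)\circ\phi\not\equiv0$.

  By compactness it suffices to prove the bound in a neighborhood,
  independent of $P$, of each point $z_0\in\bar D$. Put
  $a=\phi_1(z_0)$ and choose a local coordinate $\zeta$ centered at
  $z_0$ with $\phi_1=a+\zeta^k$, $k\ge1$. Fix a small $\e>0$ such that
  $(\xi x_1)\circ\phi$ has no zeros on $\{|\zeta|=\e\}$. For
  $\theta\in[0,2\pi]$ let $\chi(\theta)$ be the value of $\phi$ at
  $\zeta=\e e^{i\theta}$, and put $v=1/((\xi x_1)\circ\chi)$. Then
  $\dot\chi_1=ik(\chi_1-a)$, and \eqref{eq:parallel} gives
  \[
    \dot\chi=ik(\chi_1-a)\,v\,\xi(\chi),\qquad
    \dot v=-ik(\chi_1-a)\,v^3\,(\xi^2x_1)(\chi).
  \]
  So the real and imaginary parts of $(\chi,v)$ form a Noetherian
  chain $\tilde\chi:[0,2\pi]\to\R^{2n+2}$.

  The number $\kappa(\tilde\chi)$ is the transcendence degree over
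  $\C$ of the field $\C(\chi,\bar\chi)$ of functions of $\theta$. By
  the identity theorem, each of $\C(\chi)$ and $\C(\bar\chi)$ has
  transcendence degree $\kappa$. Both fields contain the non-constant
  function $e^{ik\theta}$. Therefore
  \begin{equation}\label{eq:trdeg}
    \kappa(\tilde\chi)\le2\kappa-1 .
  \end{equation}

  Suppose that $f=P\circ\phi\not\equiv0$ has $N\ge1$ zeros in
  $\{|\zeta|<\e\}$, counted with multiplicities. Choose a small
  $c\in\C$ that is not a value of $f$ on $\{|\zeta|=\e\}$. By
  Rouch\'e's theorem, $f-c$ has at least $N$ zeros in the disc. So a
  continuous branch of $\arg(P\circ\chi-c)$ increases by at least
  $2\pi N$ on $[0,2\pi]$, and takes at least $2N$ distinct values in
  $\pi/2+\pi\Z$. This branch is constant on each connected component
  of the set $\{\Re(P\circ\chi-c)=0\}$, which therefore has at least
  $2N$ components. Now $\Re(P-c)$ is a real polynomial of degree at
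  most $d$ in the real and imaginary parts of $x$. By
  Theorem~\ref{thm:real} and \eqref{eq:trdeg},
  $2N\le C_{\tilde\chi}\,d^{2\kappa-1}$.
\end{proof}

\section{Examples}

\subsection{Differentially algebraic functions}

\begin{Cor}
  Let $f$ be holomorphic on $\bar D$ and satisfy a non-trivial
  algebraic differential equation of order $k$ over $\C(z)$. If
  $\deg P\le d$ and $P(z,f(z))\not\equiv0$, then $P(z,f(z))$ has
  $O_f(d^{2k+1})$ zeros in $\bar D$. If $f$ is transcendental, its
  graph $X$ satisfies $N(X,H)=O_f((\log H)^{2k+1})$.
\end{Cor}
\begin{proof}
  We may assume that the equation $A(z,f,\ldots,f^{(k)})=0$, with
  $A\in\C[z,y_0,\ldots,y_k]$, has minimal order, and minimal degree in
  $y_k$ for that order. Put $\phi=(z,f,\ldots,f^{(k)})$ and
  $S=\partial A/\partial y_k$, so that $S\circ\phi\not\equiv0$.
  Differentiating the equation gives
  $(S\circ\phi)f^{(k+1)}=B\circ\phi$ for a polynomial $B$. Thus $\phi$
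  is a parametrized trajectory of
  \[
    S\cdot\Big(\partial_z+\sum_{j<k}y_{j+1}\partial_{y_j}\Big)
    +B\,\partial_{y_k},
  \]
  and $\kappa(\phi)\le k+1$. Apply Theorem~\ref{thm:main} and
  Corollary~\ref{cor:rational}.
\end{proof}

For instance, every holomorphic solution of a Painlev\'e equation,
with arbitrary complex parameters, satisfies these bounds with
exponent $5$.

\subsection{Failure of lower bounds}

\begin{Ex}\label{ex:liouville}
  Let $\alpha>0$ be irrational. The curve $\phi(z)=(e^z,e^{\alpha z})$
  is a Zariski dense trajectory of
  $x_1\partial_{x_1}+\alpha x_2\partial_{x_2}$. For positive integers
  $p,q$ with $|q\alpha-p|\le1$, the polynomial $P=x_2^q-x_1^p$
  satisfies
  \[
    \max_{\bar D}|P\circ\phi|\le2e^p|q\alpha-p| .
  \]
  For a suitable Liouville number $\alpha$, the right hand side is
  smaller than any prescribed positive function of $q$ for infinitely
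  many pairs $p,q$. So the lower bounds behind \cite{B19,BS} fail
  without hypotheses, although the zero estimate survives. In
  particular, our results do not replace the lower bounds of
  \cite{BS}.
\end{Ex}

\subsection{Concluding remarks}\label{sec:remarks}

Let $\phi$ be a non-constant trajectory, real or complex. Some
$\kappa$ of its coordinates are algebraically independent, so the
functions $P\circ\phi$ with $\deg P\le d$ span a space of dimension at
least $\binom{d+\kappa}{\kappa}$. One can therefore prescribe
$\binom{d+\kappa}{\kappa}-1$ distinct zeros for some
$P\circ\phi\not\equiv0$. Thus for $r=1$ Theorem~\ref{thm:real} is sharp
up to the constant. For complex zeros the best exponent lies between
$\kappa$ and $2\kappa-1$, and we have not determined it when
$\kappa\ge2$.

Binyamini and Novikov \cite[Conjecture~29]{BN} conjecture that
restricted Noetherian functions generate a sharply o-minimal
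structure. Theorem~\ref{thm:uniform} gives a polynomial component
bound for sets defined by Noetherian equations. The full conjecture
concerns all definable sets, including complements of projections, and
we do not prove it here.

\end{document}
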